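\documentclass[reqno, 10pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\cB{\mathcal{B}}
\def\cG{\mathcal{G}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cU{\mathcal{U}}
\newcommand{\norm}[1]{\left\lVert #1 \right\rVert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[On the shape of the periodic Lyapunov spectrum]
{On the shape of the periodic Lyapunov spectrum for semi-invertible cocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}


\keywords{Semi-invertible linear cocycles, Lyapunov spectrum, periodic points, convexity}
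\subjclass[2020]{Primary: 37H15, 37D20; Secondary: 37C30, 37D25}

\begin{abstract}
We prove that, for every $C^\infty$ invertible cocycle over a locally maximal hyperbolic set, the closure of the set of Lyapunov vectors of periodic orbits is a finite union of convex sets. No bunching or irreducibility is assumed, a version holds for singular matrices, and the result fails in every finite regularity. For H\"older cocycles over a shift we determine all the possibilities for the largest exponent: a compact set occurs if and only if, near its maximum, it is an interval or a point.
\end{abstract}

\maketitle

\section{Introduction}

Over a hyperbolic system, the Lyapunov exponents of a H\"older cocycle with respect to an ergodic measure are limits of Lyapunov exponents of periodic orbits. This was proved by Kalinin \cite{Kal11} for invertible matrices, after work of Wang and Sun \cite{WS10}, and by Backes \cite{Bac17} for \emph{semi-invertible} cocycles, whose matrices may be singular (see \cite{KS19, BLR26} for other extensions). Thus the periodic exponents and the ergodic exponents have the same closure, which we call the \emph{Lyapunov spectrum}. These theorems leave open what this set looks like.

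For Birkhoff averages over a transitive hyperbolic system the corresponding set is convex, because an orbit that follows first one periodic orbit and then another has an intermediate average. For matrices the argument breaks down: the directions expanded along the first orbit may be contracted along the second, no matter how the two are joined. We show that the outcome depends on the regularity (precise statements are in Section \ref{sec: statements}).

\begin{theorem}\label{theo: introduction}
The Lyapunov spectrum of an invertible $C^\infty$ cocycle over a hyperbolic system is a finite union of convex sets. For $C^r$ cocycles with $r<\infty$ it may have uncountably many components. A compact subset of $\R$ is the spectrum of the largest exponent of some H\"older cocycle over a shift if and only if, near its maximum, it is an interval or a point.
\end{theorem}

The first assertion applies to the derivative of every $C^\infty$ Anosov diffeomorphism. It also yields a periodic approximation theorem for measures that are not ergodic.

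Convexity theorems for Lyapunov exponents go back to Benoist \cite{Ben97}, who considered Zariski dense semigroups; see Breuillard and Sert \cite{BS21} for the joint spectrum and Bochi \cite{Boc18} for an overview. Feng \cite{Fen09} proved that the pointwise values of the largest exponent of an irreducible locally constant cocycle form an interval. Park \cite{Par20} obtained convexity of the pointwise spectrum for fiber bunched cocycles satisfying pinching and twisting conditions. For homoclinic classes of $C^1$-generic diffeomorphisms, convexity is due to Abdenur, Bonatti, Crovisier, D\'iaz and Wen \cite{ABCDW07}, and was recently refined in \cite{DGWY26}. In all these results an irreducibility or genericity assumption provides good transitions between orbits. We make no such assumption, and our cocycles need not have holonomies.

In the opposite direction, Bochi \cite{Boc25} found a continuous cocycle with an isolated exponent that periodic orbits do not approximate; such a cocycle cannot be H\"older. In one-dimensional dynamics, critical points can produce an isolated periodic exponent, as for Chebyshev polynomials \cite{GPRR13}. Our examples show that invertible cocycles of any finite smoothness can behave much more wildly.

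To prove the positive results we replace the cocycle by finitely many operators on a Banach space. The spectral radii of their products record the periodic exponents, while the essential spectral radii are small. Such a family has only finitely many relevant irreducible pieces, and each piece gives a convex set. The finiteness argument is modelled on Ringrose's \cite{Rin62} for a compact operator (see also \cite{ST00}), and irreducibility is used in the spirit of \cite{Fen09}. In the smooth case the Banach space is an anisotropic Sobolev space of the kind developed in \cite{BT07, FRS08}.

\section{Statements}\label{sec: statements}

Let $f:X\to X$ be a homeomorphism of a compact metric space and $\cM(f)$ the set of its invariant probability measures, with the weak$^*$ topology. Given a continuous map $A:X\to M(d,\R)$, write $A^n(x)=A(f^{n-1}x)\cdots A(x)$. For $\mu\in\cM(f)$ and $1\le i\le d$ put
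\[
\sigma_i(\mu)=\inf_{n\ge1}\frac1n\int\log\norm{\Lambda^iA^n}\,d\mu\in[-\infty,+\infty).
\]
These functions are bounded above and upper semicontinuous. By Kingman's theorem they are affine and respect the ergodic decomposition. Let $\sigma_0=0$, and let $\gamma_i=\sigma_i-\sigma_{i-1}$ if $\sigma_i$ is finite and $\gamma_i=-\infty$ otherwise. Then $\gamma_1(\mu)\ge\dots\ge\gamma_d(\mu)$ are the integrated Lyapunov exponents, counted with multiplicities. If $p$ is a periodic point, $\mu_p$ denotes the invariant probability measure on its orbit and $\gamma_i(p)=\gamma_i(\mu_p)$. We study the sets
\begin{align*}
\cG_k(A)&=\overline{\{(\mu_p,\gamma_1(p),\dots,\gamma_k(p));\ p \text{ periodic},\ \gamma_k(p)>-\infty\}}\subset\cM(f)\times\R^k,\\
\cL(A)&=\overline{\{\gamma_1(p);\ p\text{ periodic},\ \gamma_1(p)>-\infty\}}\subset\R.
\end{align*}

We work in two settings. In the first, $f$ is a $C^\infty$ diffeomorphism of a closed manifold $M$ and $X\subset M$ is a locally maximal hyperbolic set. In the second, $X$ is a two-sided shift of finite type, which we take to be given by a transition matrix. In the latter case we say that $A$ has \emph{rate} $\kappa>0$ if, for some $C>0$,
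\[
\norm{A(x)-A(y)}\le Ce^{-\kappa n}\quad\text{whenever } x_i=y_i \text{ for all } |i|\le n.
\]
So $A$ is H\"older continuous exactly when it has some positive rate.

In both settings the periodic approximation theorem states that, if $A$ is H\"older, $\mu$ is ergodic and $\gamma_k(\mu)>-\infty$, then
\begin{equation}\label{eq: approximation}
(\mu,\gamma_1(\mu),\dots,\gamma_k(\mu))\in\cG_k(A).
\end{equation}
This is \cite[Theorem 2.1]{Bac17}; the convergence of the measures is shown in the last part of its proof. Hence $\cG_k(A)$ and $\cL(A)$ do not change if periodic measures are replaced by ergodic ones in their definition.

\subsection{Main results} We begin with the smooth setting.

\begin{theorem}\label{theo: smooth}
Let $X$ be a locally maximal hyperbolic set of a $C^\infty$ diffeomorphism $f:M\to M$ and let $A:M\to M(d,\R)$ be a $C^\infty$ map. Then, for every $1\le k\le d$ and $c\in\R$, the set
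\[
\{(\mu,t_1,\dots,t_k)\in\cG_k(A);\ t_k\ge c\}
\]
is a finite union of compact convex sets. In particular, if $A(x)$ is invertible for every $x\in X$, then $\cG_d(A)$ is a finite union of compact convex sets.
\end{theorem}

For H\"older cocycles this structure persists near the top of the spectrum. From now on, single points count as intervals.

\begin{theorem}\label{theo: holder}
Let $X$ be a shift of finite type and let $A:X\to M(d,\R)$ have rate $\kappa$. Suppose that $\cL(A)\neq\emptyset$ and let $\beta=\max\cL(A)$. Then, for every $c>\beta-\kappa/2$, the set $\{(\mu,t)\in\cG_1(A);\ t\ge c\}$ is a finite union of compact convex sets. In particular, $\cL(A)\cap[c,\beta]$ is a finite union of intervals.
\end{theorem}

Below $\beta-\kappa/2$ there is no restriction at all, even for invertible matrices.

\begin{theorem}\label{theo: flexibility}
Let $E\subset\R$ be a non-empty compact set.

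i) Let $X$ be an infinite transitive shift of finite type, $\kappa>0$ and $\beta=\max E$. If $E\cap[\beta-\kappa/2,\beta]$ is a finite union of intervals, then there is $A:X\to GL(5,\R)$ of rate $\kappa$ with $\cL(A)=E$.

ii) Let $X$ be an infinite transitive locally maximal hyperbolic set of a $C^\infty$ diffeomorphism of $M$ and let $1\le r<\infty$. For every sufficiently large $\beta$ there is a $C^r$ map $A:M\to GL(5,\R)$ with $\cL(A)=E\cup\{\beta\}$.
\end{theorem}

We have not tried to optimize the dimension. Theorem \ref{theo: holder} and Theorem \ref{theo: flexibility} i) immediately give the following characterization.

\begin{corollary}\label{cor: characterization}
Let $X$ be an infinite transitive shift of finite type. A non-empty compact set $E\subset\R$ equals $\cL(A)$ for some H\"older cocycle $A$ over $X$ if and only if $E\cap[\max E-\varepsilon,\max E]$ is an interval for some $\varepsilon>0$. In this case $A$ may be chosen invertible.
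\end{corollary}

Next we extend periodic approximation to measures that are not ergodic.

\begin{corollary}\label{cor: nonergodic}
In the setting of Theorem \ref{theo: smooth}, suppose that $A$ is invertible on $X$. Then the ergodic measures can be divided into finitely many Borel sets with the following property. If almost all ergodic components of $\mu\in\cM(f)$ lie in one of these sets, then there are periodic points $p_n$ such that $\mu_{p_n}\to\mu$ and $\gamma_i(p_n)\to\gamma_i(\mu)$ for every $i=1,\dots,d$.
\end{corollary}

\begin{proof}
Using \eqref{eq: approximation}, assign each ergodic $\nu$ to the first of the convex sets that contains $(\nu,\gamma_1(\nu),\dots,\gamma_d(\nu))$. A compact convex set contains the barycenter of every probability measure on it.
\end{proof}

\begin{corollary}\label{cor: derivative}
For a locally maximal hyperbolic set of a $C^\infty$ diffeomorphism, the closure of the set of Lyapunov vectors of the derivative, over all ergodic measures, is a finite union of compact convex sets. For every $r<\infty$ there is a $C^r$ diffeomorphism with a transitive locally maximal hyperbolic set for which this closure has uncountably many components.
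\end{corollary}

\begin{proof}
Embed $M$ in some $\R^d$ and let $A(x)$ be the orthogonal projection onto $T_xM$ followed by $Df(x)$. The first $\dim M$ exponents of this semi-invertible cocycle are those of $Df$, so Theorem \ref{theo: smooth} applies with $k=\dim M$.

For the second claim, apply Theorem \ref{theo: flexibility} ii) to a hyperbolic automorphism $f$ of $\mathbb T^2$ and a Cantor set $E$. Multiply $A$ by a constant so that it expands every vector by more than $\norm{Df}$. The map $(x,v)\mapsto(fx,A(x)v)$ extends to a $C^r$ diffeomorphism of $\mathbb T^2\times\R P^5$. The set $\mathbb T^2\times\{0\}$ is hyperbolic and locally maximal, and on it the derivative is $Df\oplus A$, whose largest exponent is that of $A$.
\end{proof}

One convex set is not enough in Theorem \ref{theo: smooth}. Even for transitive $X$, the set $\cL(A)$ may be disconnected.

\begin{example}\label{ex: isolation}
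Let $H\subset X$ be a compact invariant set which is \emph{isolated}, that is, $H=\bigcap_{n\in\Z}f^n(U)$ for some neighborhood $U$ of $H$. Take $\lambda>0$ and a continuous function $g\ge0$ that vanishes near $H$ and is positive outside $U$. Define $v=(v_1,v_2)$ by
\[
v_1(x)=\sum_{n\ge0}e^{-\lambda n}g(f^nx),\qquad v_2(x)=\sum_{n\ge1}e^{-\lambda n}g(f^{-n}x).
\]
Then $v_1+v_2>0$ outside $H$. Let $t=g/(v_1+v_2)$, extended by zero to $H$, and
\[
R(x)=\begin{pmatrix}1&0\\0&e^{-2\lambda}\end{pmatrix}
\begin{pmatrix}1-t(x)&-t(x)\\t(x)&1+t(x)\end{pmatrix}.
\]
The second factor has determinant one and sends $v$ to $(v_1-g,v_2+g)$. Therefore $R(x)v(x)=e^{-\lambda}v(fx)$ and $\det R=e^{-2\lambda}$. It follows that, for every periodic point $p$,
\begin{equation}\label{eq: isolation}
\gamma_1(p)=0\ \text{ if } p\in H,\qquad \gamma_1(p)=-\lambda\ \text{ if } p\notin H.
\end{equation}

Now take $X=\{0,1\}^\Z$, $H=\{0^\infty\}$, $g(x)=x_0$ and $\lambda=\log3$. Then $v$ embeds $X$ in the plane as an affine horseshoe. On its two rectangles we have $t=0$ and $t=1/(v_1+v_2)$, respectively. So $R$ is a $C^\infty$ invertible cocycle over a horseshoe, and $\cL(R)=\{-\log3,0\}$. In particular, Corollary \ref{cor: nonergodic} does not hold with a single class of ergodic measures.
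\end{example}

\section{Operator models}\label{sec: models}

Fix $k\le d$ and a continuous function $\psi:X\to\R$, and let
\[
\Phi(\mu)=\sigma_1(\mu)+\dots+\sigma_k(\mu)+\int\psi\,d\mu .
\]
For a bounded operator $T$ on a complex Banach space, $\rho(T)$ denotes its spectral radius. We write $\chi(T)$ for the infimum of the numbers $s$ such that the image of the unit ball is covered by finitely many balls of radius $s$. This is a submultiplicative seminorm that vanishes on compact operators. By Nussbaum's formula \cite{Nus70}, every point of the spectrum with modulus larger than $\lim_n\chi(T^n)^{1/n}$ is an isolated eigenvalue of finite multiplicity.

Given operators $L_a$ indexed by a finite alphabet and a word $w=w_0\dots w_{n-1}$ of length $|w|=n$, we write
\[
L_w=L_{w_{n-1}}\cdots L_{w_0}\quad\text{and}\quad \ell(w)=\frac1{|w|}\log\rho(L_w).
\]

\begin{definition}
A \emph{model for $\Phi$ above $b\in\R$} is a finite family of bounded operators $L_a$ on a complex Banach space $\cB$, together with a periodic measure $\mu_w$ for each word $w$ with $\ell(w)>b$, such that:
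\begin{itemize}
\item[(M1)] for some $n\ge1$ we have $\chi(L_w)<e^{bn}$ for all words $w$ of length $n$;
\item[(M2)] $\ell(w)\le\Phi(\mu_w)$ whenever $\ell(w)>b$, and every periodic measure $\mu$ with $\Phi(\mu)>b$ equals $\mu_w$ for some $w$ with $\ell(w)=\Phi(\mu)$;
\item[(M3)] if the words $u$, $v$ and $w_i=g\,v^{m_i}h\,u^{n_i}$ all satisfy $\ell>b$, and if $n_i,m_i\to\infty$ and $n_i|u|/|w_i|\to t$, then $\mu_{w_i}\to t\mu_u+(1-t)\mu_v$.
\end{itemize}
\end{definition}

The aim of this section is the following result.

\begin{proposition}\label{prop: convex}
If $\Phi$ has a model above $b$, then there are finitely many compact convex subsets of $\cG_k(A)$ whose union contains $(\mu_p,\gamma_1(p),\dots,\gamma_k(p))$ for every periodic point $p$ with $\Phi(\mu_p)>b$.
\end{proposition}

By an \emph{invariant subspace} we mean a closed subspace preserved by every $L_a$. If $Z$ is a quotient of two invariant subspaces, let $\ell_Z(w)$ be defined as $\ell(w)$, using the operators induced on $Z$. We call $Z$ \emph{large} if $\ell_Z(w)>b$ for some $w$. We call $Z$ \emph{reduced} if it has no invariant subspace $Y$ such that both $Y$ and $Z/Y$ are large.

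\begin{lemma}\label{lem: chain}
There are invariant subspaces $0=Y_0\subset Y_1\subset\dots\subset Y_m=\cB$ such that every $Y_j/Y_{j-1}$ is reduced.
\end{lemma}

\begin{proof}
Replacing $n$ in (M1) by a multiple, we may assume that for each word $w$ of length $n$ the image of the unit ball under $L_w$ is covered by finitely many balls of radius $e^{bn}/2$. Fix these covers and consider any finite chain of invariant subspaces.

If $Y_j/Y_{j-1}$ is large then, by submultiplicativity, some $L_w$ with $|w|=n$ has norm greater than $e^{bn}$ on it. So there is $y_j\in Y_j$ with $\norm{y_j}\le1$ such that the distance from $L_wy_j$ to $Y_{j-1}$ is greater than $e^{bn}$. If $i<j$ correspond to the same word $w$, then $L_wy_i\in Y_{j-1}$, so no ball of the cover contains both $L_wy_i$ and $L_wy_j$. Hence the number of large quotients is at most the total number of balls. A chain with the greatest possible number of large quotients has the required property.
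\end{proof}

\begin{lemma}\label{lem: mixing}
Let $Z$ be reduced, let $u,v$ be words with $\ell_Z(u)>b$ and $\ell_Z(v)>b$, and let $t\in(0,1)$. Then there are words $w_i=g\,v^{m_i}h\,u^{n_i}$ with $n_i,m_i\to\infty$ and $n_i|u|/|w_i|\to t$ such that
\[
\liminf_{i\to\infty}\ell_Z(w_i)\ge t\,\ell_Z(u)+(1-t)\,\ell_Z(v).
\]
\end{lemma}

\begin{proof}
All operators in this proof act on $Z$. Let $U=L_u/\rho(L_u)$ and $V=L_v/\rho(L_v)$. Passing from $\cB$ to $Z$ at most doubles $\chi$. So by (M1) and Nussbaum's formula, the spectra of $U$ and $V$ on the unit circle consist of finitely many isolated eigenvalues of finite multiplicity. Let $P$ and $Q$ be the corresponding spectral projections and let $D$ bound their ranks. Then $\norm{U^nP}$ and $\norm{V^nQ}$ grow at most polynomially, while $\norm{U^n(1-P)}$ and $\norm{V^n(1-Q)}$ decay exponentially. Let $\mathcal A$ be the linear span of the operators $L_w$, the empty word included. By Runge's theorem, $P$ and $Q$ belong to the norm closure $\overline{\mathcal A}$.

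We first find words $g,h$ with
\begin{equation}\label{eq: trace}
\tr(PL_hQL_g)\ne0.
\end{equation}
Let $\xi\ne0$ belong to $PZ$ or to $QZ$, and let $Y=\overline{\mathcal A\xi}$. This subspace contains an eigenvector of $U$ or of $V$ with eigenvalue of modulus one, so it is large. Hence $Z/Y$ is not large. The images of $PZ$ and $QZ$ in $Z/Y$ must then be zero, since otherwise they would contain such an eigenvector. Thus $Y$ contains $PZ$ and $QZ$. These spaces are finite dimensional, so $P\mathcal A\xi=PZ$ and $Q\mathcal A\xi=QZ$.

Take $0\ne\xi\in PZ$. By what we just proved, there are $S,S'\in\mathcal A$ with $QS\xi\ne0$ and $PS'QS\xi=\xi$. The finite rank operator $PS'QS$ is not nilpotent, so one of its positive powers has non-zero trace. That power has the form $PS''QS$ with $S''\in\overline{\mathcal A}$. By continuity and bilinearity we obtain \eqref{eq: trace}.

Let $T_{n,m}=U^nPL_hV^mQL_g$. On $PZ$ the operator $U^{-n}$ is a linear combination of $1,U,\dots,U^{D-1}$ with coefficients that grow at most polynomially in $n$, and similarly for $V^{-m}$ on $QZ$. So $\tr T_{0,0}$ is a linear combination of the numbers $\tr T_{n+i,m+j}$, $0\le i,j<D$, with polynomially bounded coefficients. By \eqref{eq: trace} we can therefore choose $n_i,m_i\to\infty$ with $n_i|u|/|w_i|\to t$ such that $T_i=T_{n_i,m_i}$ satisfies
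\[
|\tr T_i|\ge|w_i|^{-C},\qquad\norm{T_i}\le|w_i|^{C},
\]
for some constant $C$. Moreover, $E_i=U^{n_i}L_hV^{m_i}L_g-T_i$ is exponentially small in $|w_i|$.

The rank of $T_i$ is at most $D$. So $\rho(T_i)\ge|w_i|^{-C}/D$, and there is a radius $s_i\in(\rho(T_i)/2,\rho(T_i))$ at distance at least $\rho(T_i)/4D$ from the modulus of every eigenvalue. Also, $T_i$ is annihilated by a monic polynomial of degree at most $D+1$ whose roots are $0$ and eigenvalues of $T_i$. Hence the resolvent of $T_i$ on the circle $|z|=s_i$ is bounded by a power of $|w_i|$. For large $i$, then, none of the operators $T_i+\tau E_i$, $0\le\tau\le1$, has spectrum on this circle. The spectral projection for the exterior of the circle depends continuously on $\tau$ and is non-zero for $\tau=0$. Consequently $\rho(T_i+E_i)\ge s_i$, that is,
\[
\rho(L_{w_i})\ge\frac{|w_i|^{-C}}{2D}\,\rho(L_u)^{n_i}\rho(L_v)^{m_i}.
\]
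The lemma follows by taking logarithms.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: convex}]
We use the coordinates $\sigma=(\sigma_1,\dots,\sigma_k)$, which differ from $(\gamma_1,\dots,\gamma_k)$ by a linear isomorphism. For each quotient $Z$ given by Lemma \ref{lem: chain} and each $\varepsilon>0$, let $W_Z(\varepsilon)$ be the set of words $w$ with
\[
\ell_Z(w)>b\quad\text{and}\quad\ell_Z(w)>\Phi(\mu_w)-\varepsilon .
\]
Let $C_Z(\varepsilon)$ be the closure of $\{(\mu_w,\sigma(\mu_w));\ w\in W_Z(\varepsilon)\}$ and let $C_Z=\bigcap_{\varepsilon>0}C_Z(\varepsilon)$. These sets are compact, because each $\sigma_j$ is bounded above and $\Phi(\mu_w)\ge\ell(w)\ge\ell_Z(w)>b$. Since $\ell(w)=\max_Z\ell_Z(w)$, condition (M2) shows that $\bigcup_ZC_Z$ contains the point of every periodic measure with $\Phi>b$.

It remains to prove that $C_Z$ is convex. Let $u,v\in W_Z(\varepsilon)$, $t\in(0,1)$ and $\mu=t\mu_u+(1-t)\mu_v$. As $\Phi$ is affine, the words $w_i$ of Lemma \ref{lem: mixing} satisfy
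\[
\liminf_i\ell_Z(w_i)>\max\{b,\Phi(\mu)-\varepsilon\}.
\]
By (M3) we have $\mu_{w_i}\to\mu$, and so $\limsup_i\sigma_j(\mu_{w_i})\le\sigma_j(\mu)$ for every $j$. Hence $w_i\in W_Z(\varepsilon)$ for large $i$. On the other hand $\Phi(\mu_{w_i})\ge\ell_Z(w_i)>\Phi(\mu)-\varepsilon$ for large $i$, which forces $\liminf_i\sigma_j(\mu_{w_i})\ge\sigma_j(\mu)-\varepsilon$ for every $j$. Thus $C_Z(\varepsilon)$ contains a point $(\mu,s)$ such that each $s_j$ is within $\varepsilon$ of $t\sigma_j(\mu_u)+(1-t)\sigma_j(\mu_v)$.

Given two points of $C_Z$, we apply this to words $u,v\in W_Z(\varepsilon)$ whose points converge to them as $\varepsilon\to0$. The sets $C_Z(\varepsilon)$ are closed and nested, so the convex combination belongs to $C_Z$.
\end{proof}

\section{Proof of the main results}

\subsection{Smooth cocycles}

Let $f$, $X$, $A$, $k$ and $c$ be as in Theorem \ref{theo: smooth}. Put
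\[
B=A\otimes\Lambda^2A\otimes\dots\otimes\Lambda^kA\quad\text{and}\quad\psi=-\log\left|\det Df|_{E^u}\right|,
\]
and let $D$ be the size of the matrices $B(x)$. The largest exponent of $B$ is $\sigma_1+\dots+\sigma_k$. We will construct a model for $\Phi$ above an arbitrary $b\in\R$.

We use some standard consequences of hyperbolicity. There are $\delta,C>0$ and $\theta\in(0,1)$ such that, if $p\in X$, $x\in M$ and $d(f^jx,f^jp)\le\delta$ for $0\le j\le n$, then
\begin{equation}\label{eq: shadow}
d(f^jx,f^jp)\le C\theta^{\min\{j,n-j\}}\big(d(x,p)+d(f^nx,f^np)\big)
\end{equation}
for $0\le j\le n$; see \cite[Proposition 6.4.16]{KH95}. Taking $\delta$ small, the volume lemma \cite[Lemma 4.7]{Bow75} gives, for periodic $p\in X$ and $0<\varepsilon\le\delta$,
\begin{equation}\label{eq: volume}
\operatorname{vol}\{x;\ d(f^jx,f^jp)\le\varepsilon\text{ for }0\le j\le n\}\asymp\exp\Big(n\int\psi\,d\mu_p\Big),
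\end{equation}
with constants independent of $n$.

The map $F(x,\xi)=(fx,(Df(x)^{T})^{-1}\xi)$ on $T^*M$ is hyperbolic over $X$. Hence there are a compact neighborhood $\cU$ of $X$ with $\bigcap_{n\in\Z}f^n(\cU)=X$, an integer $n_0\geq 1$ and a smooth function $\alpha:T^*M\setminus0\to[0,1]$, homogeneous of degree zero, such that:
\begin{itemize}
\item[(C1)] if $x\in\cU$ and $F(x,\xi)\in\supp\alpha$, then $\alpha=1$ near $(x,\xi)$;
\item[(C2)] if $x,\dots,f^{n_0-1}x\in\cU$, then $|F^{n_0}(x,\xi)|\le|\xi|/2$ when $F^{n_0}(x,\xi)\in\supp\alpha$, and $|F^{n_0}(x,\xi)|\ge2|\xi|$ when $\alpha(x,\xi)<1$.
\end{itemize}
Indeed, extend the splitting $\xi=\xi_++\xi_-$ into expanded and contracted parts to a neighborhood of $X$, and use an adapted norm. Take $\alpha$ equal to one on the cones $|\xi_+|\le|\xi_-|$ over points near $X$ and supported in slightly wider cones, and then take $\cU$ small. Properties (C1) and (C2) are the usual invariance and expansion of cone fields.

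Choose finitely many smooth functions $\zeta_a:M\to[0,1]$ whose supports lie in $\cU$ and have diameter less than $\delta$, and such that the interiors of the sets $\{\zeta_a=1\}$ cover $X$. For $u\in C^\infty(M,\C^D)$ define
\[
L_au=\left(\frac{\zeta_a\,Bu}{|\det Df|}\right)\circ f^{-1}.
\]
If $|w|=n$ and $\zeta_w=\prod_{j<n}\zeta_{w_j}\circ f^j$, then for smooth $\varphi$ and $u$,
\begin{equation}\label{eq: pairing}
\langle\varphi,L_wu\rangle:=\int\varphi\cdot L_wu\,dx=\int\zeta_w(x)\,\varphi(f^nx)\cdot B^n(x)u(x)\,dx .
\end{equation}

We use the classical pseudodifferential calculus \cite[Section 18.1]{Hor85}. Let $\Pi$ be a scalar operator of order zero with principal symbol $\alpha$ and wave front set contained in $\supp\alpha$. For $s\ge1$, let $\cB$ be the closure of the smooth functions in the Banach space of distributions for which
\[
\norm u=\norm{\Pi u}_{H^s}+\norm u_{H^{-s}}
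\]
is finite.

\begin{lemma}\label{lem: essential}
The operators $L_a$ extend boundedly to $\cB$. If $s$ is large enough, they satisfy {\rm(M1)}.
\end{lemma}

\begin{proof}
Let $R$ be a matrix pseudodifferential operator of order zero with principal symbol $r$, and let $J_n=\sup|\det Df^n|^{1/2}$. For all $t\in\R$ and $\varepsilon>0$ there is $C$ such that
\begin{equation}\label{eq: symbol}
\norm{(Rv)\circ f^{-n}}_{H^t}\le\Big(J_n\sup_{x,\xi}\norm{r(x,\xi)}\frac{|F^n(x,\xi)|^t}{|\xi|^t}+\varepsilon\Big)\norm v_{H^t}+C\norm v_{H^{t-1}} .
\end{equation}
Indeed, by invariance of the calculus under diffeomorphisms, this reduces to the fact that an operator of order zero is bounded on $L^2$ by the supremum of its principal symbol plus $\varepsilon$, up to a term of lower order.

For $|w|=n$ write $L_wu=(G_wu)\circ f^{-n}$, where $G_w=\zeta_wB^n/|\det Df^n|$. Then $\Pi L_wu=(R_wu)\circ f^{-n}$, where $R_w$ has order zero and principal symbol $(\alpha\circ F^n)G_w$. The wave front set of $R_w$ lies in $F^{-n}(\supp\alpha)$ and over $\supp\zeta_w$. By (C1), $\alpha=1$ near this set. So a parametrix for $\Pi$ gives $R_w=R'_w\Pi$ modulo a smoothing operator, with $R_w'$ having the same principal symbol as $R_w$. Thus
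\begin{equation}\label{eq: first half}
\norm{\Pi L_wu}_{H^s}\le\norm{(R'_w\Pi u)\circ f^{-n}}_{H^s}+C\norm u_{H^{-s-1}} .
\end{equation}
For $n=1$ this shows that $L_a$ is bounded on $\cB$, since it is bounded on $H^{-s}$.

Now let $n=n_0$. We estimate \eqref{eq: first half} by \eqref{eq: symbol} with $t=s$ and the first part of (C2). Next we write
\[
L_wu=(G_w(1-\Pi)u)\circ f^{-n}+(G_w\Pi u)\circ f^{-n}.
\]
We estimate the first term in $H^{-s}$ by \eqref{eq: symbol} with $t=-s$ and the second part of (C2). The $H^{-s}$ norm of the second term is at most $C\norm{\Pi u}_{H^{s-1}}$. Taking $\varepsilon=2^{-s}$ we get
\[
\norm{L_wu}\le K2^{-s}\norm u+C_s\big(\norm{\Pi u}_{H^{s-1}}+\norm u_{H^{-s-1}}\big),
\]
where $K=1+J_{n_0}\max_{|w|=n_0}\sup\norm{G_w}$ does not depend on $s$. By Rellich's theorem, the unit ball of $\cB$ is totally bounded for the norm in parentheses. So $\chi(L_w)\le2K2^{-s}$, which is less than $e^{bn_0}$ for large $s$.
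\end{proof}

Fix such an $s$. For a word $w$ let
\[
\ell_*(w)=\sup_{\varphi,u\in C^\infty}\ \limsup_{m\to\infty}\frac1{m|w|}\log|\langle\varphi,L_w^mu\rangle| .
\]
Clearly $\ell_*(w)\le\ell(w)$. Equality holds if $\ell(w)>b$. Indeed, in this case $L_w$ has an isolated eigenvalue $z_0$ of modulus $\rho(L_w)$, with spectral projection $P_0\neq 0$. Smooth functions are dense in $\cB$ and separate distributions, so $\langle\varphi,P_0u\rangle\ne0$ for some smooth $\varphi,u$. Then $\langle\varphi,(z-L_w)^{-1}u\rangle$ has a pole at $z_0$, which gives $\ell_*(w)\ge\ell(w)$.

If $\ell_*(w)>-\infty$, then no $\zeta_{w^m}$ vanishes identically. By compactness there is a point $p$ such that $f^jp\in\supp\zeta_{w_j}$ for all $j\in\Z$, where the indices of $w$ are taken modulo $|w|$. Any such point lies in $X$. It is unique by \eqref{eq: shadow}, and hence $f^{|w|}p=p$. We say that $w$ \emph{codes} $p$ and put $\mu_w=\mu_p$.

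\begin{lemma}\label{lem: radius}
If $w$ codes $p$, then $\ell_*(w)\le\Phi(\mu_p)$. Equality holds if $\zeta_{w_j}=1$ near $f^jp$ for every $j$.
\end{lemma}

\begin{proof}
Let $T=B^{|w|}(p)$, so that $\Phi(\mu_p)=\frac1{|w|}\log\rho(T)+\int\psi\,d\mu_p$. For $n=m|w|$ write
\[
B^n(x)=(T+E_{m-1})\cdots(T+E_0),\qquad E_i=B^{|w|}(f^{i|w|}x)-T .
\]
Given $\varepsilon>0$, choose an operator norm in which $\norm T\le\rho(T)+\varepsilon$. If $\zeta_{w^m}(x)\ne0$ then, by \eqref{eq: shadow}, all but a bounded number of the $E_i$ have norm less than $\varepsilon$. So $\norm{B^n(x)}\le C_\varepsilon(\rho(T)+2\varepsilon)^m$. The inequality now follows from \eqref{eq: pairing} and \eqref{eq: volume}.

For the equality we may assume $\rho=\rho(T)>0$. Then $\norm{T^m}\asymp(m+1)^e\rho^m$ for some integer $e\ge0$. Let $\omega\ge0$ be a smooth function supported in the $\varepsilon$-ball around $p$ and equal to one on the closed $\varepsilon/2$-ball, and let
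\[
\omega_m(x)=\zeta_{w^m}(x)\,\omega(x)\,\omega(f^nx).
\]
If $\omega_m(x)\ne0$, then \eqref{eq: shadow} gives $\norm{E_i}\le C\varepsilon\theta^{d_i}$, where $d_i=\min\{i,m-i\}$.

Expand the product $B^n(x)$. Each term consists of some factors $E_i$ separated by powers of $T$. Attach to $E_i$ the power applied just before it if $i<m/2$, and the power applied just after it otherwise. That power has exponent at most $d_i$, and exactly one power is left unattached. Therefore
\[
\norm{B^n(x)-T^m}\le C(m+1)^e\rho^m\Big(\prod_{i<m}\big(1+C'\varepsilon(d_i+1)^e\theta^{d_i}\big)-1\Big).
\]
If $\varepsilon$ is small, this is at most $\norm{T^m}/2$ for all $m$. So the matrix $\int\omega_mB^n\,dx$ has norm at least $\frac12\norm{T^m}\int\omega_m\,dx$. For small $\varepsilon$ we also have $\omega_m(x)=1$ whenever $d(f^jx,f^jp)\le\varepsilon/2$ for $0\le j\le n$. By \eqref{eq: volume}, the norm of this matrix is then at least a constant times $e^{n\Phi(\mu_p)}$. Its entries are of the form \eqref{eq: pairing}, with $\varphi$ and $u$ equal to $\omega$ times coordinate vectors. Hence $\ell_*(w)\ge\Phi(\mu_p)$.
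\end{proof}

\begin{proof}[Proof of Theorem \ref{theo: smooth}]
Every periodic point is coded by a word satisfying the equality condition of Lemma \ref{lem: radius}. Since $\ell_*\le\ell$, with equality when $\ell>b$, this gives (M2). Condition (M3) follows from \eqref{eq: shadow}, and (M1) is Lemma \ref{lem: essential}. So $\Phi$ has a model above every $b$.

Take $b=\frac{k(k+1)}2(c-1)+\min\psi$. Every point of $\cG_k(A)$ with $t_k\ge c$ is a limit of points given by periodic orbits with $\gamma_k(p)>c-1$, and these satisfy $\Phi(\mu_p)>b$. So it belongs to one of the sets of Proposition \ref{prop: convex}. Intersecting these sets with $\{t_k\ge c\}$ proves the first claim. If $A$ is invertible on $X$, then $\gamma_d$ is bounded below, which gives the second.
\end{proof}

\subsection{H\"older cocycles}

We now prove Theorem \ref{theo: holder}. The factor $1/2$ has the same origin as in Sinai's reduction of two-sided H\"older functions to one-sided ones: a term of size $e^{-\kappa n}$ depends on about $2n$ symbols.

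A map of rate $\kappa$ on a subshift extends to the full shift with the same rate and the same image. Indeed, for $x$ outside the subshift, evaluate the map at a point of the subshift, chosen once and for all, that extends the longest admissible central word of $x$. We extend $A$ in this way and multiply it by the indicator of the set where the transition $x_0x_1$ is allowed. The new periodic orbits have exponent $-\infty$, so $\cG_1(A)$ is unchanged. We may thus assume that $X$ is a full shift.

The limit of $\frac1n\log\sup\norm{A^n}$ is the supremum of $\gamma_1$ over ergodic measures \cite[Appendix A]{Mor13}. By \eqref{eq: approximation} it equals $\beta$. Choose $b$ and $\varepsilon>0$ with $\beta+\varepsilon-\kappa/2<b<c$, so that $\norm{A^n}\le C_\varepsilon e^{(\beta+\varepsilon)n}$ for all $n$.

We replace $(f,A)$ by $(f^N,B)$, where $B=A^N$ and $N$ is large. Averaging measures along $f$ and dividing exponents by $N$ defines a continuous affine map from $\cG_1(B)$ onto $\cG_1(A)$. So by Proposition \ref{prop: convex}, with $k=1$ and $\psi=0$, it suffices to construct a model above $bN$ for the largest exponent of $B$. From now on the letters are blocks of $N$ old letters, and $f$ denotes the shift on these.

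If $x_i=y_i$ for $|i|\le n$, a telescoping sum gives $\norm{B(x)-B(y)}\le K\theta^{2n}$, where
\[
K=Ce^{(\beta+\varepsilon)N},\qquad\theta=e^{-\kappa N/2},
\]
and $C$ does not depend on $N$. We may also assume $\norm B\le K$. Fix $N$ so large that $2\theta\le1$ and
\[
q:=4K\theta<e^{bN}.
\]
For $n\ge1$, let $B_{\le n}(x)$ be the value of $B$ at the sequence obtained from $x$ by replacing each $x_i$ with $|i|>n$ by a fixed letter. Put $B_1=B_{\le1}$ and $B_n=B_{\le n}-B_{\le n-1}$ for $n\ge2$. Then $B=\sum_{n\ge1}B_n$ and $\norm{B_n}\le K\theta^{2n-2}$.

Fix $x\in X$. A \emph{configuration} on an integer interval $[i,i')$ is a choice of an integer $n_j\ge1$ for each $j\in[i,i')$. Its \emph{value} is the matrix
\[
B_{n_{i'-1}}(f^{i'-1}x)\cdots B_{n_i}(f^ix).
\]
We say that it \emph{covers} the integers that lie in one of the intervals $[j-n_j+2,\,j+n_j-1]$. Such an interval has $2n_j-2$ elements and, if it is not empty, contains $j$ and $j+1$. Consider the configurations on an interval of length $l$ that cover at least $l-1$ integers. The sum of the norms of their values is at most
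\begin{equation}\label{eq: cluster}
K^l(2\theta)^{l-1}\Big(\sum_{n\ge1}2^{-(2n-2)}\Big)^l\le C_0q^l,\qquad C_0=\frac1{2\theta}.
\end{equation}

For $i<i'$, let $W(i,i')$ be the sum of the values of the configurations on $[i,i')$ that cover exactly $i+1,\dots,i'-1$. This matrix depends only on the word $x_{i-1}\dots x_{i'}$, and we also denote it by $W(x_{i-1}\dots x_{i'})$. By \eqref{eq: cluster}, its norm is at most $C_0q^{i'-i}$. Let $S(i,i')$ be the sum of the values of the configurations on $[i,i')$ that cover neither $i$ nor $i'$, and let $S(i,i)=Id$. Summing over each $n_j$ separately, or else grouping the configurations according to their uncovered integers, we get
\begin{equation}\label{eq: renewal}
S(i,i')=\prod_{i\le j<i'}B_{\le\min\{j-i+1,\,i'-j\}}(f^jx)=\sum_{i=i_0<\dots<i_r=i'}W(i_{r-1},i_r)\cdots W(i_0,i_1),
\end{equation}
where the product is ordered from right to left.

Let $\cB$ be the space of functions $F$, from words $y$ of length at least two to $\C^d$, such that $\norm F=\sup_yq^{-|y|}|F(y)|$ is finite. For a letter $a$ define
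\[
(L_aF)(y)=F(ay)+W(ay)F(ay_0),
\]
where $y_0$ is the first letter of $y$. The first term is an operator of norm at most $q$, and the second is a bounded operator of finite rank. So $\chi(L_a)\le q<e^{bN}$, which is (M1). Let $\mu_w$ be the measure on the periodic orbit $\dots www\dots$. Condition (M3) is then obvious. Condition (M2), and with it Theorem \ref{theo: holder}, follows from the next lemma.

\begin{lemma}
For every word $w$, the largest exponent $\gamma$ of $B$ with respect to $\mu_w$ satisfies $\max\{q,e^{\ell(w)}\}=\max\{q,e^\gamma\}$.
\end{lemma}

\begin{proof}
Let $x$ be the periodic point with $x_{-1}x_0x_1\ldots=www\dots$, and put
\[
s=\limsup_{n\to\infty}\ \sup_i\norm{S(i,i+n)}^{1/n}.
\]
We show that both $e^\gamma$ and $e^{\ell(w)}$ lie between $s$ and $\max\{q,s\}$.

Given $\eta>0$, all but a bounded number of the factors of the product in \eqref{eq: renewal} are $\eta$-close to $B(f^jx)$. As in the proof of Lemma \ref{lem: radius}, this gives $s\le e^\gamma$.

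Conversely, $B^n(x)$ is the sum of the values of all configurations on $[0,n)$. Those that cover all of $[0,n]$ contribute at most $C_0q^n$. Group the others according to the first and the last uncovered integers $i\le i'$ in $[0,n]$. Each group contributes a product $E^+S(i,i')E^-$. Here $E^-$ is a sum over configurations on $[0,i)$ that cover $0,\dots,i-1$, and $E^+$ is a sum over configurations on $[i',n)$ that cover $i'+1,\dots,n$. By \eqref{eq: cluster}, $\norm{E^-}\le C_0q^i$ and $\norm{E^+}\le C_0q^{n-i'}$. Hence $e^\gamma\le\max\{q,s\}$.

Now take $F\in\cB$. Let $F_0=F$, $F_{n+1}=L_{x_{n-1}}F_n$ and $v_n=F_n(x_{n-1}x_n)$. By induction on $n$, for every word $y$ that starts with $x_{n-1}$,
\begin{equation}\label{eq: iterates}
F_n(y)=F(x_{-1}\dots x_{n-2}\,y)+\sum_{i=0}^{n-1}W(x_{i-1}\dots x_{n-2}\,y)\,v_i .
\end{equation}
Taking $y=x_{n-1}x_n$ and using \eqref{eq: renewal} we obtain
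\begin{equation}\label{eq: vn}
v_n=\sum_{i=0}^nS(i,n)F(x_{-1}\dots x_i).
\end{equation}
We have $|v_n|\le q^2\norm{F_n}$. Applying \eqref{eq: vn} to functions $F$ supported on a single word $x_{-1}\dots x_i$, with $0\le i<|w|$, we get $s\le e^{\ell(w)}$.

Finally, $F_{n+1}$ depends only on the values of $F_n$ on words that start with $x_{n-1}$. So \eqref{eq: iterates} gives
\[
\norm{F_{n+1}}\le C\Big(q^n\norm F+\sum_{i<n}q^{n-i}|v_i|\Big).
\]
By \eqref{eq: vn}, $|v_i|\le C_\eta(\max\{q,s\}+\eta)^i\norm F$ for every $\eta>0$. Hence $e^{\ell(w)}\le\max\{q,s\}$.
\end{proof}

\subsection{Cocycles with prescribed spectrum}

The main step in the proof of Theorem \ref{theo: flexibility} is a construction in dimension two.

\begin{proposition}\label{prop: construction}
Let $\kappa>0$ and let $E\subset\R$ be a compact set with maximum $\beta$. Suppose that $E\cap[\beta-\kappa/2,\beta]$ is the union of the closed intervals $I_1,\dots,I_s$. Then there is a cocycle of rate $\kappa$ over the full shift on $2s+2$ symbols, with values in the $2\times2$ matrices of positive determinant, such that the following holds. For every periodic point $p$, either $\gamma_1(p)\in E$ or $\gamma_1(p)<\min E$. Moreover, the values of the first kind are dense in $E$.
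\end{proposition}

\begin{proof}
The alphabet is the union of the pairs $\{0,1\}$ and $\{a_i,b_i\}$, $1\le i\le s$. Let $\phi(0)=\phi(1)=\beta$, and let $\phi(a_i)$ and $\phi(b_i)$ be the endpoints of $I_i$. Put $\Delta=\beta-\min E$ and fix $\lambda>2\Delta$ so large that
\[
\eta:=2e^{-(\lambda-2\Delta)}\le\tfrac12e^{-2\kappa}.
\]
Let $e_1,e_2,\dots$ be a dense sequence in $E\cap(-\infty,\beta-\kappa/2)$, with no terms if this set is empty. Put $\delta_k=\beta-e_k\in(\kappa/2,\Delta]$. Choose integers $1=N_0<N_1<N_2<\cdots$ growing so fast that, with $M_k=N_{k-1}+1$,
\[
2N_k\delta_k\ge\kappa(N_k+M_k).
\]
Define $V_k=2e^{-2N_k\lambda}\cosh(2N_k(\lambda-\delta_k))$. Then
\begin{equation}\label{eq: Vk}
e^{-2N_k\Delta}\le e^{-2N_k\delta_k}\le V_k\le2e^{-2N_k\delta_k}\le2e^{-\kappa(N_k+M_k)} .
\end{equation}

\emph{Markers.} An integer $j$ is a \emph{marker} of a sequence $x$ if $x_{j-1}$ and $x_j$ belong to different pairs, or if $x_{j-1}x_j=10$. It is \emph{regular of type $k$} if
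\[
x_{j-N_k-M_k}\dots x_{j+N_k+M_k-1}=0^{M_k}1^{N_k}0^{N_k}1^{M_k},
\]
and \emph{irregular} if this holds for no $k$. A marker has at most one type. We need two observations.

(a) A marker of type $k$ is at distance at least $N_k+M_k$ from every other marker. Consequently, if there is a marker at distance $\tau>0$ from a marker $j$, then the letters at distance at most $\tau+1$ from $j$ determine whether $j$ is regular, and its type.

(b) Consecutive regular markers have the same type. Indeed, if the types are $k$ and $k'$, then the word between the markers is $0^{N_k}1^{N_{k'}}$. So $N_k\ge M_{k'}>N_{k'-1}$ and $N_{k'}\ge M_k>N_{k-1}$, which gives $k=k'$. It follows that the periodic orbits which have markers, all of them regular, are exactly those of the points $p_k=(0^{N_k}1^{N_k})^\infty$.

\emph{The cocycle.} Put $V(j)=V_k$ if $j$ is a marker of type $k$. A \emph{path} from a marker $j$ is a sequence of markers $j=j_0,j_1,\dots,j_m$, with $m\ge1$ and repetitions allowed, such that:
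\begin{itemize}
\item each $j_{i+1}$ is the marker immediately before or immediately after $j_i$;
\item $j_1,\dots,j_{m-1}$ are regular and $j_m$ is irregular.
\end{itemize}
Its \emph{length} is $T=\sum_i|j_{i+1}-j_i|$ and its \emph{weight} is $e^{-\lambda T}\prod_{0<i<m}V(j_i)^{-1}$.

By (a) and \eqref{eq: Vk}, we have $V(j_i)^{-1}\le e^{2\Delta|j_{i+1}-j_i|}$ whenever $j_i$ is regular. So the weight is at most $e^{-(\lambda-2\Delta)T}$. There are at most $2^T$ paths of length $T$ from $j$, so their total weight is at most $\eta^T$. Let $S(j)<\infty$ be the total weight of all the paths from $j$. At irregular markers we define $V(j)=S(j)$. Now let
\[
G(x)=\begin{pmatrix}V(0)&-1\\1&0\end{pmatrix}\ \text{ if $0$ is a marker of $x$},\qquad G(x)=Id\ \text{ otherwise},
\]
and
\[
B(x)=\diag(e^\lambda,e^{-\lambda})\,G(x)\in SL(2,\R),\qquad A(x)=e^{\phi(x_0)-\lambda}B(x).
\]

\emph{Regularity.} Suppose that $x_i=y_i$ for $|i|\le n$, where $n\ge1$, and that $0$ is a marker. Write $V(0)=V'+V''$, where $V'$ vanishes if the marker $0$ is irregular and $V''$ vanishes if it is regular. If, for one of the two sequences, $0$ has a type $k$ with $N_k+M_k\le n$, then $V'(x)=V'(y)$. Otherwise both values are at most $2e^{-\kappa n}$, by \eqref{eq: Vk}.

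By (a), the letters in $[-2T-1,2T+1]$ determine the paths of length $T$ from $0$, together with the regularity and the types of all their markers. So the paths with $2T+1\le n$ contribute equally to $V''(x)$ and $V''(y)$. The others contribute at most $\sum_{T\ge n/2}\eta^T\le2e^{-\kappa n}$. Hence $A$ has rate $\kappa$.

\emph{Exponents.} If a periodic point has no markers, then $G=Id$ along its orbit and $\gamma_1$ is the average of $\phi$. All its letters belong to one pair. So these averages form a dense subset of $I_1\cup\dots\cup I_s$.

Next, $B^{2N_k}(p_k)$ has determinant one and trace $e^{2N_k\lambda}V_k=2\cosh(2N_k(\lambda-\delta_k))$. So the largest exponent of $A$ at $p_k$ is $(\beta-\lambda)+(\lambda-\delta_k)=e_k$.

By (b), every other periodic point has an irregular marker. Fix such a point. Put $z_j=1$ at its irregular markers and $z_j=S(j)/V(j)$ at its regular ones. Let $j^-<j<j^+$ be consecutive markers. Splitting the paths from $j$ according to their first step, we get
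\[
V(j)z_j=S(j)=e^{-\lambda(j-j^-)}z_{j^-}+e^{-\lambda(j^+-j)}z_{j^+}.
\]
So at the marker $j$ the matrix $G$ sends the vector $\xi_j=(z_j,\,e^{-\lambda(j-j^-)}z_{j^-})$ to $(e^{-\lambda(j^+-j)}z_{j^+},\,z_j)$. The following $j^+-j$ diagonal factors send this vector to $\xi_{j^+}$. The sequence $\xi_j$ is periodic, and it is non-zero at irregular markers. Thus the product of $B$ over a period has eigenvalue one and determinant one, and both exponents of $B$ vanish. The largest exponent of $A$ is then at most $\beta-\lambda<\min E$.
\end{proof}

\subsection{Conclusion of the proof}

It remains to transfer this construction to the given base. We place it on a horseshoe and use Example \ref{ex: isolation} to lower the exponents of all other orbits.

\begin{proof}[Proof of Theorem \ref{theo: flexibility}]
i) Write $E\cap[\beta-\kappa/2,\beta]$ as a union of $s$ closed intervals and let $m=2s+2$. Since $X$ is infinite and transitive, some symbol has two different first return words $u$ and $w$. The $m$ words
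\[
u^mw\,u^iw\,u^{m-1-i}w,\qquad0\le i<m,
\]
have the same length $l$ and can be concatenated freely. A concatenation splits uniquely into copies of $u$ and $w$, and the words above begin exactly at the occurrences of $u^m$. So the set $H$ of all concatenations is a subshift of finite type, and hence it is isolated. It is a disjoint union $H_0\cup f(H_0)\cup\dots\cup f^{l-1}(H_0)$, where $f^l$ acts on $H_0$ as the full shift on $m$ symbols.

Define $A_0$ on $H_0$ by Proposition \ref{prop: construction}, applied to the rate $l\kappa$ and the set $lE$. Put $A_0=Id$ on $H\setminus H_0$. Then $A_0$ has rate $\kappa$ on $H$, and we extend it to $X$ with the same rate and the same image. Let $R$ be the cocycle of Example \ref{ex: isolation}, with $g$ locally constant and $\lambda>\kappa$ so large that
\begin{equation}\label{eq: lambda}
\log\sup\norm{A_0}-\lambda<\min E .
\end{equation}
It has rate $\kappa$, because $v_1+v_2$ has rate $\kappa$ and is bounded away from zero on the support of $g$. Define
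\[
A=(A_0\otimes R)\oplus\big(e^{\min E}\big):X\to GL(5,\R).
\]
Largest exponents add under tensor products. So by \eqref{eq: isolation} and \eqref{eq: lambda}, the largest exponent of $A$ at a periodic point outside $H$ is $\min E$. At a periodic point of $H$ it is the maximum of $\min E$ and the largest exponent of $A_0$. Proposition \ref{prop: construction} now gives $\cL(A)=E$.

ii) We may assume that $r$ is an integer. The set $X$ contains a transverse homoclinic orbit. Hence it contains a locally maximal set conjugate to an infinite transitive shift of finite type (see \cite[Section 6.5]{KH95}). Inside that set we construct $H$ and $H_0$ as above, with $m=4$. Then $H$ is isolated in $M$.

Since $f$ and $f^{-1}$ are Lipschitz, there are $c_1,c_2>0$ such that two points of $H_0$ whose codes differ somewhere in $[-n,n]$ are at distance at least $c_1e^{-c_2n}$. Let $\kappa=(r+1)c_2$ and take any $\beta$ with $l(\beta-\max E)>\kappa/2$. Apply Proposition \ref{prop: construction} to the rate $\kappa$ and the set $l(E\cup\{\beta\})$, for which $s=1$, and define $A_0$ on $H$ as before. Then
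\[
\norm{A_0(x)-A_0(y)}\le C\,d(x,y)^{r+1}\quad\text{for } x,y\in H .
\]
By Whitney's extension theorem, $A_0$ extends to a $C^r$ map on $M$, with vanishing derivatives on $H$. As $H$ is a Cantor set, it is covered by finitely many disjoint open sets, on each of which $A_0$ is as close as we like to a constant matrix of positive determinant. Such matrices form a connected open set. So we can modify $A_0$ outside a neighborhood of $H$ to obtain a $C^r$ map $M\to GL(2,\R)$.

Finally, carry out the construction of Example \ref{ex: isolation} on $M$, with $g$ smooth. The $C^r$ norms of $g\circ f^{\pm n}$ grow at most exponentially in $n$. So $R$ is of class $C^r$ when $\lambda$ is large, and we may also require \eqref{eq: lambda}. As in part i), the cocycle $A=(A_0\otimes R)\oplus(e^{\min E})$ over $X$ satisfies $\cL(A)=E\cup\{\beta\}$.
\end{proof}

\end{document}
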